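\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\cE{\mathcal E}
\def\cU{\mathcal U}
\def\d{\,\mathrm d}
\def\eps{\varepsilon}
\def\one{\mathbf 1}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Activated random walk on general graphs]{Critical density of activated random walk on general graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the critical density $\rho_c$ of activated random walk with small sleep rate $\lambda$. Let $r(\lambda)$ be the probability that a lone particle falls asleep at its starting point. We show that, on every ergodic unimodular random graph of finite expected degree, $\rho_c$ lies between $r(\lambda)$ and $6\int_0^\lambda r(s)\d s/s$. The ratio $\rho_c/r(\lambda)$ tends to $1$ when $r(\lambda)/\lambda$ is slowly varying. It is always $O(\log(1/\lambda)/\log\log(1/\lambda))$, and this uniform bound is optimal. Additionally, $\rho_c=O(\lambda^{1/3})$ on every infinite graph where $\rho_c$ is finite, again with optimal exponent. For all finite graphs, we give spectral conditions for polynomial and for exponential fixation time. The main tool is a determinantal bound on the correlation functions of the stationary state. As applications, $\rho_c$ is of order $\lambda^{8/13}$ on the planar uniform spanning tree and of order $\lambda\log(1/\lambda)$ on planar supercritical percolation clusters.
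\end{abstract}

\maketitle

\section{Introduction}

Activated random walk with sleep rate $\lambda>0$ on a graph $G$ is a continuous-time Markov process in which each vertex holds either a number $k\ge0$ of active particles or one sleeping particle. Writing $P$ for the transition matrix of simple random walk, its generator is
\[
\Omega f(\eta)=\sum_{x:\,\eta(x)\ge1}\eta(x)\sum_yP(x,y)\big(f(\eta^{x,y})-f(\eta)\big)+\lambda\sum_{x:\,\eta(x)=1}\big(f(\eta^{x})-f(\eta)\big).
\]
Here $\eta(x)$ is the number of active particles at $x$. The configuration $\eta^{x,y}$ is obtained by moving a particle from $x$ to $y$ and waking any sleeper at $y$, and $\eta^x$ by putting the particle at $x$ to sleep.

The process is a basic model of self-organized criticality \cite{DRS}. Isolated particles come to rest, while crowded ones keep each other moving. Suppose that $G$ is infinite, and start from independent Poisson($\rho$) numbers of active particles. Fix a vertex $o$ and kill the particles that leave a finite set $V$. We say that the system \emph{stays active} if the number of jumps from $o$ tends to infinity as $V$ increases to $G$, and that it \emph{fixates} otherwise. The \emph{critical density} $\rho_c=\rho_c(\lambda)$ is the infimum of the $\rho$ for which the system stays active almost surely.

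Before stating our results, we review what is known about $\rho_c$. A general account of the model can be found in \cite{Ro}.

On $\Z^d$, one has $\lambda/(1+\lambda)\le\rho_c<1$ \cite{RS,ST,BGH,HRR,Ta,FG,Hu,AFG}. For small $\lambda$, Asselah, Forien and Gaudilli\`ere \cite{AFG} predicted that $1/\rho_c$ is comparable to the mean number of sites that a lone particle visits before falling asleep. This gives the orders $\sqrt\lambda$, $\lambda\log(1/\lambda)$ and $\lambda$ for $d=1$, $d=2$ and $d\ge3$. The first was established in \cite{ARS} and the third in \cite{AFG}. For $d=2$, the lower bound is due to Kaufman and Meisel \cite{KM}, and \cite{AFG} gives an upper bound $\lambda\log^a(1/\lambda)$ for some $a$.

The prediction can be formulated on any graph. Let $L=I-P$, and let
\[
r_x(\lambda)=\lambda(\lambda+L)^{-1}(x,x)=\int_0^\infty\lambda e^{-\lambda t}\,e^{-tL}(x,x)\d t
\]
be the probability that a lone particle started at $x$ falls asleep at $x$. On a Cayley graph, the mean number of visited sites is exactly $1/r_o(\lambda)$. It is shown in \cite{KM} that $\rho_c\ge r_o(\lambda)$ on $\Z^d$ and on a wide class of transitive graphs. In the other direction, $\rho_c$ is at most $\lambda$ times the Green function at $o$ \cite{JKM,KM}. This is asymptotically sharp for transient Cayley graphs, but says nothing in the recurrent case, where upper bounds have come from constructions designed for $\Z$ and $\Z^2$.

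Much less is known without transitivity. Shellef \cite{Sh} proved that $\rho_c\le1$ on graphs of bounded degree, and asked which values $\rho_c$ can take on general graphs. The comb is studied in \cite{JMM}. Among finite graphs, a slow phase with exponential fixation time has been found on cycles \cite{BGHR} and on tori \cite{FG,AFG}. We are not aware of earlier estimates that adapt to the geometry of an arbitrary graph.

\medskip

All our graphs are simple, connected and locally finite. A random rooted graph $(G,o)$ is \emph{unimodular} if $\E\sum_xF(G,o,x)=\E\sum_xF(G,x,o)$ for all measurable, isomorphism-invariant $F\ge0$. It is \emph{ergodic} if events that do not depend on the root have probability $0$ or $1$; see \cite{AL}. Let $\cU$ be the class of infinite ergodic unimodular random graphs with $\E[\deg o]<\infty$. For such a graph $\rho_c$ is deterministic, and we set
\[
r(\lambda)=\E[r_o(\lambda)].
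\]
Our main results are as follows.

\begin{theorem}\label{t:main}
For every graph in $\cU$ and every $\lambda>0$,
\[
r(\lambda)\le\rho_c(\lambda)\le6\int_0^\lambda\frac{r(s)}{s}\d s.
\]
If $r(\lambda)/\lambda$ is slowly varying at $0$, then $\rho_c(\lambda)\sim r(\lambda)$ as $\lambda\to0$.
\end{theorem}

\begin{theorem}\label{t:log}
For every graph in $\cU$ and every $\lambda\le1/20$,
\[
\rho_c(\lambda)\le C\,\frac{\log(1/\lambda)}{\log\log(1/\lambda)}\;r(\lambda).
\]
For every small enough $\lambda$, some graph in $\cU$ satisfies the reverse inequality with $C$ replaced by $c$.
\end{theorem}

\begin{theorem}\label{t:any}
Let $G$ be any infinite graph, and let $h_0(x)$ be the probability that simple random walk from $x$ hits $o$. If $\sum_xh_0(x)<\infty$, the system fixates at every density. Otherwise,
\[
\rho_c(\lambda)\le C\lambda^{1/3}.
\]
If all degrees are at most $\Delta$, then the sum diverges and $\rho_c(\lambda)\le C\sqrt{\Delta\lambda}$. For every $\lambda<1$, some graph of bounded degree has $\rho_c(\lambda)\ge\lambda^{1/3}/30$.
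\end{theorem}

\begin{theorem}\label{t:finite}
Let $G$ have $n\ge2$ vertices, and let $0=\theta_0<\theta_1\le\dots\le\theta_{n-1}$ be the eigenvalues of $L$. Start from any configuration of $N\ge1$ active particles, and let $\tau$ be the total number of jumps made before all of them are asleep.
\begin{enumerate}
\item If $N\le\sum_{i\ge1}\frac{\lambda}{\lambda+\theta_i}$, then $\E[\tau]\le3n^5$.
\item For every $t\ge1$, we have $\P[\tau\le t]\le8n^3\,t\,2^{-N}\prod_{i\ge1}\big(1+\frac\lambda{\theta_i}\big)$.
\item If $N\ge C\lambda^{1/3}n$, then $\P[\tau\le2^{N/2}]\le4\cdot2^{-N/4}$.
\end{enumerate}
\end{theorem}

Thus the prediction $\rho_c\asymp r(\lambda)$ holds on every graph in $\cU$ up to a logarithmic factor, and we identify the worst case of that factor. The first inequality of Theorem~\ref{t:main} is an adaptation of \cite{KM}; the main contribution lies in the upper bounds. These are informative only for small $\lambda$.

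When return probabilities decay like a power, the critical density is governed by the spectral dimension.

\begin{corollary}\label{c:dim}
Consider a graph in $\cU$ with $\E[e^{-tL}(o,o)]\asymp t^{-d_s/2}$ as $t\to\infty$, where $d_s>0$. As $\lambda\to0$, we have $\rho_c\asymp\lambda^{d_s/2}$ if $d_s<2$, $\rho_c\sim r(\lambda)\asymp\lambda\log(1/\lambda)$ if $d_s=2$, and $\rho_c\sim\lambda\sum_k\E[P^k(o,o)]$ if $d_s>2$.
\end{corollary}

In particular, this closes the gap between the bounds of \cite{AFG} and \cite{KM} on $\Z^2$. It also applies to disordered graphs.

\begin{corollary}\label{c:ex}
As $\lambda\to0$, we have $\rho_c\asymp\lambda^{8/13}$ on the uniform spanning tree of $\Z^2$. On the infinite cluster of supercritical bond percolation on $\Z^d$, we have $\rho_c\sim r(\lambda)$, which is of order $\lambda\log(1/\lambda)$ for $d=2$ and of order $\lambda$ for $d\ge3$.
\end{corollary}

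We now outline the proofs. Section~\ref{s:remind} recalls the site-wise construction and the stationary state $S$ of the system on a finite set with a sink. In Section~\ref{s:stat} we prove our main estimate. If $g$ is the Green function, then for every set $B$,
\[
\P[B\subseteq S]\le\Big(\frac{\lambda}{1+\lambda}\Big)^{|B|}\det\big(g(x,y)\big)_{x,y\in B}.
\]
The case $|B|=1$ is in \cite{JKM,KM}. To prove the general case, we count all the ways of toppling $B$ that leave one particle on each of its sites. The mean of this count can only increase when particles are removed from the target configuration. For very large removals, a law of large numbers evaluates it as the volume of a parallelepiped. Looking at all stable odometers together is also the starting point of the one-dimensional theory of \cite{HJJ}, and sums over possible sets of sleepers are used in \cite{FG,AFG}. Here such a sum is computed exactly, as a single determinant.

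In Section~\ref{s:finite}, we bound the number of small eigenvalues of $L$ uniformly over all graphs and prove Theorem~\ref{t:finite}. In Section~\ref{s:infinite}, we apply the determinantal bound on each level set of the probability of hitting $o$. This shows that many particles reach $o$, with no assumption of amenability, and gives the upper bounds on $\rho_c$. Section~\ref{s:ex} contains the corollaries and the extremal examples.

\medskip

\noindent\textbf{Notations.} We write $p=\lambda/(1+\lambda)$, $\N=\{0,1,\dots\}$, and $d_x$ for the degree of $x$. Norms and adjoints refer to $\ell^2(d)$, where $L$ is self-adjoint with spectrum in $[0,2]$. For a matrix $M$, the matrix $M_U$ is its restriction to $U\times U$. The symbol $\one_U$ denotes the indicator of $U$, and also multiplication by it. The constants $c,C>0$ are universal and may change from line to line, while those implicit in $\asymp$ may depend on the graph.

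\section{A reminder on activated random walk}\label{s:remind}

A \emph{network} is a finite set $V$ with a substochastic matrix $Q$ whose Green function $g=\sum_{k\ge0}Q^k$ is finite. For $W\subseteq V$, we write $g^W=(I-Q_W)^{-1}$.

We use the site-wise construction \cite{RS,Ro} in the following form. Each $x\in V$ carries a stack of \emph{arrows} $Y_x(1),Y_x(2),\dots$ and a stack of \emph{marks} $\sigma_x(0),\sigma_x(1),\dots$, all independent. An arrow at $x$ points to $y\in V$ with probability $Q(x,y)$. With the remaining probability it is an \emph{exit}, which may carry a label recording where the particle goes. Marks are Bernoulli($p$), and $\sigma_x(i)=1$ means that a sleep instruction lies between the $i$th and the $(i+1)$th jumps from $x$.

Let $\eta\in\N^V$ be a configuration of active particles. For $u\in\N^V$, put
\[
\eta_u(x)=\eta(x)-u(x)+\big|\{(y,i):1\le i\le u(y),\ Y_y(i)=x\}\big|.
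\]
We say that $u$ is \emph{stable at} $x$ if $\eta_u(x)\le\sigma_x(u(x))$; negative values of $\eta_u$ are allowed. A \emph{legal toppling} increases $u$ by one at a site where it is not stable.

Let $v$ be stable everywhere. If $u\le v$ and $u(x)=v(x)$, then $u$ is stable at $x$. Hence legal topplings started from $0$ never exceed $v$. In whatever order they are performed, they end at the least everywhere stable function. This is the \emph{least action principle}. We call this function the \emph{odometer} $m=m(\eta)$, and set $S(\eta)=\{x:\eta_m(x)=1\}$. The pair $(m,S(\eta))$ has the law of the jump counts and the final set of sleepers of the continuous-time process.

We read a mark only when a particle is alone on it, and we topple at once if the mark is $0$. With this convention, an active particle that is alone at a site always sits on an unread mark.

The same description applies to a finite graph without exits, where $\tau=\sum_xm(x)$ is infinite if no stable function exists. On an infinite graph, the odometers of the networks $(V,P_V)$ increase with $V$ to a limit $m$, and the system stays active when $m(o)=\infty$. Almost surely this does not depend on $o$, since a site that topples infinitely often sends infinitely many particles to each neighbor.

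Given $\zeta\in\N^V$, move the particles of $\zeta$ one after another along the arrows, ignoring the marks, until each has exited. Let $\alpha(\zeta)\in\N^V$ count the arrows used. The trajectories are independent $Q$-walks. The stacks shifted by $\alpha(\zeta)$ are independent of these walks and have the original law. Moving particles out in this way is a device from \cite{ST} and \cite{LL}.

\begin{lemma}\label{l:shift}
Let $m'$ denote the odometer for the stacks shifted by $\alpha(\zeta)$. Then $m(\eta+\zeta)\le\alpha(\zeta)+m'(\eta)$, with equality if $\eta\ge\one_V$.
\end{lemma}

\begin{proof}
The function $\alpha(\zeta)+u$ is stable for $\eta+\zeta$ if and only if $u$ is stable for $\eta$ with the shifted stacks. This gives the inequality. If $\eta\ge\one_V$, each jump counted in $\alpha(\zeta)$ is made from a site with at least two particles, and is thus legal. Then $m(\eta+\zeta)\ge\alpha(\zeta)$, and equality follows.
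\end{proof}

We write $S=S(\one_V)$. Its law is the stationary law of the chain that repeatedly adds a particle and stabilizes \cite{LL}, and we call $S$ the \emph{stationary state}. Applying Lemma~\ref{l:shift} to $\eta+\one_V$ in two ways, we obtain
\begin{equation}\label{e:compare}
\alpha(\eta)+m'(\one_V)\le\alpha(\one_V)+m''(\eta),
\end{equation}
where $m'$ and $m''$ use the stacks shifted by $\alpha(\eta)$ and $\alpha(\one_V)$ respectively. Counting the exits used on both sides of \eqref{e:compare} gives the following.

\begin{lemma}\label{l:dom}
For every $\eta\in\N^V$, the variable $|S(\eta)|$ is stochastically dominated by $|S|$.
\end{lemma}

\section{The stationary state}\label{s:stat}

We first record the lower bound of Kaufman and Meisel \cite{KM}, which relies on the weak stabilization of Stauffer and Taggi \cite{ST}. We include the proof, since we need it on a general network.

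\begin{lemma}\label{l:KM}
Let $q_x=p\sum_{k\ge0}(1-p)^kQ^k(x,x)$. For every $\eta$ and $x$,
\[
\P[x\in S(\eta)]\ge q_x\,\P[\eta(x)+m(x)\ge1].
\]
\end{lemma}

\begin{proof}
Perform legal topplings for as long as possible, toppling $x$ only when it holds at least two particles. If $x$ ends up empty, then it was never occupied, and $\eta(x)=m(x)=0$. Otherwise, one particle sits on an unread mark at $x$ and all other sites are stable. Call this a \emph{trial}.

With probability $p$ the mark is $1$, and the stabilization ends with $x\in S(\eta)$. If the mark is $0$, the particle jumps and we follow it. At each site that it enters, it can legally jump again with conditional probability at least $1-p$. It therefore returns to $x$ with probability at least $\kappa=\sum_{k\ge1}(1-p)^{k-1}f_k$, where $f_k$ is the probability that the $Q$-walk first returns to $x$ at time $k$. A return leads to a new trial. Given that there is a first trial, $x\in S(\eta)$ has probability at least $p\sum_{i\ge0}((1-p)\kappa)^i=q_x$.
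\end{proof}

\begin{proposition}\label{p:det}
For every network and every non-empty $B\subseteq V$,
\[
\P[B\subseteq S]\le p^{|B|}\det g_B.
\]
\end{proposition}

\begin{proof}
Throughout, $\eta=\one_V$. For $j\in\N^B$, let $u^j$ be the least function that equals $j$ on $B$ and is stable on $V\setminus B$. It is obtained by using the first $j_x$ arrows at each $x\in B$, and then stabilizing the network $V\setminus B$. Define
\[
F(j)=\big(1-\eta_{u^j}(x)\big)_{x\in B}\in\Z^B,\qquad \nu(v)=\sum_{j\in\N^B}\P[F(j)=v]\quad(v\in\Z^B).
\]

\emph{Step 1: $\P[B\subseteq S]\le p^{|B|}\nu(0)$.} Let $j$ be the restriction of $m$ to $B$. By minimality, $u^j\le m$. As $u^j=m$ on $B$, it follows that $u^j$ is stable on $B$ as well, so that $u^j=m$. Hence, if $B\subseteq S$, there is a $j$ with $F(j)=0$ and $\sigma_x(j_x)=1$ for all $x\in B$. Since $F$ does not depend on the marks in $B$, a union bound gives the claim.

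\emph{Step 2: $\nu(v+\one_x)\ge\nu(v)$ for all $v\in\Z^B$ and $x\in B$.} Let $\alpha=\alpha(\one_x)$ count the arrows used by one walk from $x$ to an exit, and let $\bar\alpha$ be its restriction to $B$. Primes will refer to the stacks shifted by $\alpha$.

Fix $j\in\N^B$ and put $u=u^{\bar\alpha+j}$. We claim that $u\ge\alpha$. If not, consider the first moment at which the walk needs an arrow that is not counted in $u$, say at $y$. Then $\alpha(y)>u(y)$, so $y\notin B$. At that moment the walk has left $y$ exactly $u(y)$ times, and has entered it $u(y)+1$ times along arrows counted in $u$. Thus $\eta_u(y)\ge2$, which contradicts stability at $y$.

For every $w\in\N^V$, we have $\eta_{\alpha+w}=\eta'_w-\one_x$. So, off $B$, the function $\alpha+w$ is stable exactly where $w$ is stable for the shifted stacks. Together with the claim, this gives $u^{\bar\alpha+j}=\alpha+(u')^j$, and therefore
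\[
F(\bar\alpha+j)=F'(j)+\one_x.
\]
Consequently $|\{j:F(j)=v+\one_x\}|\ge|\{j:F'(j)=v\}|$. Since $F'$ has the law of $F$, we conclude by taking expectations.

\emph{Step 3: $\nu(0)\le\det g_B$.} Let $K(x,y)$ be the probability that the $Q$-walk from $x\in B$ makes its first return to $B$ at $y$. Then $M=I-K$ is the inverse of $g_B$. Write $|j|=\sum_xj_x$, and view $j$ as a row vector.

By the equality in Lemma~\ref{l:shift}, applied to $V\setminus B$, we can compute $u^j$ in two stages. First, the $|j|$ particles sent from $B$ walk independently until they return to $B$ or exit. Then $\one_{V\setminus B}$ is stabilized, which sends at most $|V|$ further particles to $B$. The mean of the vector of returns in the first stage is $jK$. Hoeffding's inequality thus yields
\[
\P\big[\|F(j)-jM\|_\infty>|j|^{2/3}+|V|\big]\le2|B|\,e^{-2|j|^{1/3}},
\]
which is summable over $j\in\N^B$. By Step 2, as the integer $T$ tends to infinity with the network fixed,
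\begin{align*}
T^{|B|}\nu(0)&\le\sum_{j\in\N^B}\P\big[F(j)\in\{0,\dots,T-1\}^B\big]\\
&\le O(1)+\big|\big\{j\in\N^B:\operatorname{dist}_\infty(jM,[0,T]^B)\le|j|^{2/3}+|V|\big\}\big|.
\end{align*}
As $M$ is invertible, every $j$ in the last set has $|j|=O(T)$, and so lies within distance $O(T^{2/3})$ of the parallelepiped $[0,T]^BM^{-1}$. The number of such lattice points is at most $(1+o(1))T^{|B|}\det g_B$. Dividing by $T^{|B|}$ finishes the proof.
\end{proof}

We will use Proposition~\ref{p:det} through the identities
\begin{equation}\label{e:expand}
(1+w)^{|S\cap U|}=\sum_{B\subseteq S\cap U}w^{|B|},\qquad\sum_{B\subseteq U}a^{|B|}\det M_B=\det(I+a\one_UM).
\end{equation}
In particular,
\begin{equation}\label{e:mgf}
\E\big[2^{|S|}\big]\le\det(I+pg).
\end{equation}

\section{Small eigenvalues and finite graphs}\label{s:finite}

Let $U$ be a finite proper subset of a graph. The operator $L_U=I-P_U$ is positive definite. For $s>0$, set
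\[
R_U(s)=\tr\big(s(s+L_U)^{-1}\big),\qquad D_U(s)=\log\det(I+sL_U^{-1})=\int_0^s\frac{R_U(t)}t\d t.
\]
The function $R_U(s)$ is increasing, and $R_U(s)/s$ is decreasing. Killing lowers return probabilities, so
\begin{equation}\label{e:RU}
\frac{s}{1+s}|U|\le R_U(s)\le\sum_{x\in U}r_x(s).
\end{equation}

The next lemma is a version with killing of an eigenvalue bound of Lyons and Oveis Gharan \cite{LO}. We prove it by cutting up a spanning tree, a technique used in \cite{MMVY} to obtain estimates for the contact process that are uniform over graphs.

\begin{lemma}\label{l:count}
We have $R_U(s)\le Cs^{1/3}|U|$. If all degrees are at most $\Delta$, we also have $R_U(s)\le C\sqrt{\Delta s}\,|U|$. The same bounds hold for $D_U(s)$.
\end{lemma}

\begin{proof}
For $f$ vanishing outside $U$, let $\cE(f)=\langle f,L_Uf\rangle$ be the sum of $(f(x)-f(y))^2$ over all edges $\{x,y\}$. Fix an integer $k\ge1$.

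Contract the complement of $U$ to one vertex $\partial$, and choose a spanning tree of the resulting graph. Let $\partial=y_0,y_1,\dots,y_{2|U|}$ be a walk that traverses each edge of the tree twice. Impose the conditions $f(y_{ik})=0$ for $1\le i\le2|U|/k$. By the Cauchy--Schwarz inequality on each stretch of $k$ steps,
\begin{equation}\label{e:tour}
\sum_{x\in U}f(x)^2\le2k^2\cE(f).
\end{equation}

Let $W=\{x\in U:d_x>k\}$ and $A=\one_WP_U$. Since the graph is simple,
\[
\tr(AA^*)=\sum_{x\in W}\ \sum_{y\in U:\,y\sim x}\frac1{d_xd_y}\le\frac{|U|}k.
\]
Hence at most $4|U|/k$ singular values of $A$ exceed $1/2$. After imposing that many further linear conditions, we have $\|Af\|\le\|f\|/2$. Now $\one_Wf=Af+\one_WL_Uf$ and $\|L_Uf\|^2\le2\cE(f)$, so
\[
\|\one_Wf\|^2\le\tfrac12\|f\|^2+4\cE(f).
\]
By \eqref{e:tour}, $\|\one_{U\setminus W}f\|^2\le2k^3\cE(f)$. Therefore $\|f\|^2\le12k^3\cE(f)$ on a subspace of codimension at most $6|U|/k$.

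Let $\mathcal N(\delta)$ be the number of eigenvalues of $L_U$ smaller than $\delta$. We have shown that $\mathcal N(1/(12k^3))\le6|U|/k$ for all $k\ge1$, so $\mathcal N(\delta)\le C\delta^{1/3}|U|$ for all $\delta>0$. If degrees are at most $\Delta$, then \eqref{e:tour} alone gives $\mathcal N(1/(2\Delta k^2))\le2|U|/k$, so $\mathcal N(\delta)\le C\sqrt{\Delta\delta}\,|U|$. The lemma follows from $R_U(s)=\int_0^\infty\mathcal N(\delta)\,s(s+\delta)^{-2}\d\delta$.
\end{proof}

\begin{corollary}\label{c:logfactor}
If $\lambda\le1/20$ and $w=\log(1/\lambda)$, then $D_U(2w\lambda)\le Cw\,R_U(\lambda)$.
\end{corollary}

\begin{proof}
Split the integral defining $D_U(2w\lambda)$ at $\lambda^3$ and at $\lambda$. By Lemma~\ref{l:count} and \eqref{e:RU}, the first part is at most $C\lambda|U|\le CR_U(\lambda)$. By the monotonicity of $R_U(s)$ and of $R_U(s)/s$, each of the other two is at most $2wR_U(\lambda)$.
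\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:finite}]
Fix a vertex $o$, let $V$ be the set of the other vertices, and let $S$ be the stationary state of $(V,P_V)$. The eigenvalues $\theta'_1\le\dots\le\theta'_{n-1}$ of $L_V$ satisfy $\theta_{i-1}\le\theta_i'\le\theta_i$ by interlacing. All mean hitting times in $G$ are at most $n^3$. In particular the row sums of $L_V^{-1}$ are at most $n^3$, so $1/\theta_1'\le n^3$.

We begin with parts (2) and (3). For $j\in\N$, add to the initial configuration on $V$ the particles sent by the first $j$ arrows at $o$. Let $S_j$ be the set of sleepers left when this configuration is stabilized in $V$. Suppose that $\tau\le t$, and take $j=m(o)\le t$. As in Step 1 of Proposition~\ref{p:det}, the odometer of this stabilization is the restriction of $m$ to $V$. Hence $|S_j|\ge N-1$. By Lemma~\ref{l:dom} and \eqref{e:mgf},
\[
\P[\tau\le t]\le(t+1)\,\P[|S|\ge N-1]\le(t+1)\,2^{1-N}\det(I+pL_V^{-1}).
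\]
By interlacing, the determinant is at most $(1+n^3)\prod_{i\ge1}(1+\lambda/\theta_i)$, which gives (2). By Lemma~\ref{l:count}, it is also at most $\exp(C\lambda^{1/3}n)$, which gives (3).

For part (1), Lemma~\ref{l:KM} and interlacing give $\E|S|\ge R_V(\lambda)\ge N$. Since $|S|\le n$, it follows that $\P[|S|\ge N]\ge1/n$. We build a stable function $u$ in rounds, each made of three stages.
\begin{itemize}
\item Every particle in $V$ walks to $o$, ignoring the marks.
\item For each $x\in V$, a particle walks from $o$ until it hits $x$, ignoring the marks. The value $\eta_u(o)$ may become negative.
\item The set $V$ is stabilized by legal topplings.
\end{itemize}
After the second stage, the configuration on $V$ is $\one_V$ and the current marks are unread. The third stage thus produces a copy of $S$ that is independent of the past. If $|S|\ge N$, then $\eta_u(o)=N-|S|\le0$, so $u$ is stable everywhere and $m\le u$. Otherwise we start a new round.

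The mean number of rounds is at most $n$. Given the past, each stage uses at most $n^4$ jumps on average; for the third stage, this follows from Lemma~\ref{l:shift} with $\eta=0$. Hence $\E[\tau]\le3n^5$.
\end{proof}

\section{The critical density of infinite graphs}\label{s:infinite}

In this section $G$ is infinite. Fix $w>0$ and $\gamma\in(0,1)$, and put
\[
a=\frac{wp}{1-\gamma}.
\]
We call a pair $(\varphi,\psi)$ of non-negative functions on $G$ \emph{admissible} if, for all finite $U\subseteq U'$,
\begin{equation}\label{e:adm}
\log\det\big(I+a\one_UL_{U'}^{-1}\big)\le\sum_{x\in U}\varphi(x)+\sum_{x\in U'}\psi(x).
\end{equation}

\begin{lemma}\label{l:weighted}
Let $V$ be a finite subset of $G$, and let $Q\le P_V$ entrywise. Let $h:V\to[0,1]$ satisfy $Qh\le h$. If $(\varphi,\psi)$ is admissible, the stationary state of $(V,Q)$ satisfies
\[
\E\exp\Big(\log(1+w)\sum_{x\in S}h(x)-\sum_{x\in V}h(x)\big(\varphi(x)+\psi(x)/\gamma\big)\Big)\le1.
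\]
\end{lemma}

\begin{proof}
For $s\in(0,1)$, let $U_s=\{x\in V:h(x)>s\}$. Take $x\in U_s$ and $W\subseteq V$ with $x\in W$. Along the $Q$-walk, $h$ is a supermartingale. So from a point $y\notin U_{\gamma s}$, the walk reaches $x$ with probability at most $h(y)/h(x)\le\gamma$. Splitting the visits to $x$ at the first exit from $U_{\gamma s}$, we get
\begin{equation}\label{e:local}
g^W(x,x)\le g^{W\cap U_{\gamma s}}(x,x)+\gamma\,g^W(x,x).
\end{equation}
For $B=\{x_1,\dots,x_k\}$, Jacobi's identity for complementary minors and Cramer's rule give
\[
\det g_B=\frac{\det(I-Q_{V\setminus B})}{\det(I-Q)}=\prod_{i=1}^kg^{V\setminus\{x_1,\dots,x_{i-1}\}}(x_i,x_i).
\]
Suppose that $B\subseteq U_s$. We bound each factor using \eqref{e:local}, and then increase $Q$ to $P$. The same product formula for the network $(U_{\gamma s},P_{U_{\gamma s}})$ yields
\[
\det g_B\le(1-\gamma)^{-|B|}\det\big(L_{U_{\gamma s}}^{-1}\big)_B.
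\]
By Proposition~\ref{p:det}, \eqref{e:expand} and \eqref{e:adm},
\[
\E\exp\Big(\log(1+w)\,|S\cap U_s|-\sum_{x\in U_s}\varphi(x)-\sum_{x\in U_{\gamma s}}\psi(x)\Big)\le1.
\]
We integrate over $s\in(0,1)$ and use Jensen's inequality to move the integral into the exponent. To conclude, note that $x\in U_s$ for a set of $s$ of measure $h(x)$, and $x\in U_{\gamma s}$ for a set of measure at most $h(x)/\gamma$.
\end{proof}

We now let each jump kill the particle with probability $\eps\in(0,1)$. Let $g_\eps=\sum_k(1-\eps)^kP^k$, and let $h_\eps(x)=g_\eps(x,o)/g_\eps(o,o)$ be the probability of reaching $o$ before being killed. If $(X_k)$ is simple random walk from $o$, reversibility gives, for $F\ge0$,
\begin{equation}\label{e:rev}
\sum_xh_\eps(x)F(x)=\frac{d_o}{g_\eps(o,o)}\sum_{k\ge0}(1-\eps)^kE_o\Big[\frac{F(X_k)}{d_{X_k}}\Big].
\end{equation}
In particular $h_\eps$ is summable, and we write
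\[
\langle F\rangle_\eps=\frac{\sum_xh_\eps(x)F(x)}{\sum_xh_\eps(x)}.
\]

\begin{proposition}\label{p:active}
If $\sum_xh_0(x)=\infty$ and $(\varphi,\psi)$ is admissible, then
\[
\rho_c\le\frac1{\log(1+w)}\liminf_{\eps\to0}\,\langle\varphi+\psi/\gamma\rangle_\eps.
\]
\end{proposition}

\begin{proof}
Let $\rho>\beta$ both exceed the right-hand side. For a finite $V\not\ni o$, consider the network $(V,(1-\eps)P_V)$, and label the exits that lead to $o$. Let $h(x)$ be the probability that the walk from $x$ uses such an exit, and put $H=\sum_{x\in V}h(x)$. As $V$ increases, $h$ increases to $h_\eps$ off $o$. As $\eps\to0$, $h_\eps$ increases to $h_0$. We can therefore choose a sequence of pairs $(\eps,V)$ along which $H\to\infty$ and
\[
\sum_{x\in V}h(x)\big(\varphi(x)+\psi(x)/\gamma\big)\le\beta H\log(1+w).
\]
Below, $o(H)$ denotes a random variable whose ratio to $H$ tends to $0$ in probability. By Lemma~\ref{l:weighted} and Markov's inequality, $\sum_{x\in S}h(x)\le\beta H+o(H)$.

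Let $A(\eta)$ be the number of particles that reach $o$ when $\eta$ is stabilized in $V$. Let $Z(\eta)$ be the number that reach $o$ when they ignore the marks. To estimate $A(\one_V)$, we let each sleeper continue as an independent ghost walk, as in \cite{ST}. Every jump uses a fresh arrow, so the completed trajectories are independent walks. The total number reaching $o$ thus has mean $H$ and variance at most $H$. Given $S$, the number of ghosts reaching $o$ has mean $\sum_{x\in S}h(x)$ and variance at most $H$. Hence
\[
A(\one_V)\ge(1-\beta)H+o(H).
\]

Now let $\eta$ be the Poisson configuration. Then $Z(\eta)=\rho H+o(H)$ and $Z(\one_V)=H+o(H)$. Counting the exits to $o$ in \eqref{e:compare}, we find
\[
A''(\eta)\ge Z(\eta)+A'(\one_V)-Z(\one_V)\ge(\rho-\beta)H+o(H).
\]
So $A(\eta)$, which has the law of $A''(\eta)$, tends to infinity in probability.

Finally, the odometer of $V\cup\{o\}$ without killing is stable on $V$ for our network. It therefore brings at least $A(\eta)$ particles to $o$, and $m(o)\ge A(\eta)-1$. Thus $m(o)=\infty$ almost surely.
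\end{proof}

We need two bounds on the left-hand side of \eqref{e:adm}, which equals $\log\det(L_{U'}+a\one_U)-\log\det L_{U'}$. First, replacing $\one_U$ by the identity gives
\begin{equation}\label{e:first}
\log\det\big(I+a\one_UL_{U'}^{-1}\big)\le D_{U'}(a).
\end{equation}
Second, let $b>0$. We replace $L_{U'}+a\one_U$ by $b+L_{U'}+a\one_U$, and use that $\log\det(I+M)\le\tr M$ when $M$ has non-negative eigenvalues. This gives
\begin{equation}\label{e:second}
\log\det\big(I+a\one_UL_{U'}^{-1}\big)\le D_{U'}(b)+\frac ab\sum_{x\in U}r_x(b).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:any}, except for the example]
Suppose that $\sum_xh_0(x)<\infty$. Then $G$ is transient. By Lemma~\ref{l:shift} with $\eta=0$, the mean of $m(o)$ is at most $\rho\sum_x\sum_kP^k(x,o)<\infty$, so the system fixates.

If the sum diverges, take $w=1$ and $\gamma=1/2$. By \eqref{e:first} and Lemma~\ref{l:count}, the constant pair $(0,C\lambda^{1/3})$ is admissible, and Proposition~\ref{p:active} applies. If degrees are at most $\Delta$, the pair $(0,C\sqrt{\Delta\lambda})$ is admissible too. In that case, \eqref{e:rev} gives $\sum_xh_\eps(x)\ge1/(\Delta\eps g_\eps(o,o))$. This tends to infinity, because $P^k(o,o)\to0$ on an infinite graph.
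\end{proof}

From now on, $(G,o)\in\cU$.

\begin{lemma}\label{l:erg}
Almost surely, $\sum_xh_0(x)=\infty$. Moreover, if $F(x)=F(G,x)$ is non-negative and $\E[F(o)]<\infty$, then $\liminf_{\eps\to0}\langle F\rangle_\eps\le\E[F(o)]$ almost surely.
\end{lemma}

\begin{proof}
Under the law biased by $d_o$, the sequence $(G,X_k)$ is stationary and ergodic \cite[Section~4]{AL}. By the ergodic theorem in $L^1$,
\[
\eps\sum_{k\ge0}(1-\eps)^kE_o\Big[\frac{F(X_k)}{d_{X_k}}\Big]\longrightarrow\frac{\E[F(o)]}{\E[d_o]}
\]
in $L^1$, and hence almost surely along a subsequence. We apply this to $F$ and to the constant $1$. Both claims then follow from \eqref{e:rev} and the fact that $\eps g_\eps(o,o)\to0$.
\end{proof}

For the lower bound, we couple the killed systems by attaching a uniform variable to each arrow. Let $m_{\eps,V}$ and $S_{\eps,V}$ be the odometer and the final set of $(V,(1-\eps)P_V)$, started from the Poisson configuration. By least action, $m_{\eps,V}$ increases as $V$ increases and as $\eps$ decreases. For fixed $V$ it equals $m_{0,V}$ once $\eps$ is small enough. Hence $m_\eps=\lim_Vm_{\eps,V}$ increases to $m$ as $\eps\to0$.

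\begin{lemma}\label{l:mass}
For $\eps>0$, the sets $S_{\eps,V}$ converge pointwise to a set $S_\eps$, and $\P[o\in S_\eps]\le\rho$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:shift} and reversibility,
\[
\E[m_\eps(x)\mid G]\le\rho\sum_yg_\eps(y,x)\le\rho d_x/\eps.
\]
So $m_\eps$ is finite everywhere, and the final state at each site is eventually constant in $V$. Moreover, $\one_{S_\eps}(o)=\eta(o)-m_\eps(o)+I(o)$, where $I(o)$ counts the particles that jump into $o$. Adding independent stacks to the vertices preserves unimodularity, so $\E[I(o)]\le\E[m_\eps(o)]<\infty$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Suppose that the system stays active almost surely at density $\rho$. Letting $V$ increase to $G$ in Lemma~\ref{l:KM}, we get
\[
\P[o\in S_\eps\mid G]\ge p\sum_{k\ge0}(1-p)^k(1-\eps)^kP^k(o,o)\;\P[m_\eps(o)\ge1\mid G].
\]
The right-hand side increases to $r_o(\lambda)$ as $\eps\to0$. Lemma~\ref{l:mass} thus gives $\rho\ge r(\lambda)$.

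For the upper bounds, let $\Phi_x(b)=\int_0^br_x(s)\d s/s$ and $\Phi(b)=\E[\Phi_o(b)]$. We may assume that $\Phi$ is finite. It is increasing and concave, and $D_U(b)\le\sum_{x\in U}\Phi_x(b)$ by \eqref{e:RU}.

Take $w=1$ and $\gamma=1/2$, so that $a\le2\lambda$. By \eqref{e:first}, the pair $\varphi=0$, $\psi(x)=\Phi_x(2\lambda)$ is admissible. Proposition~\ref{p:active} and Lemma~\ref{l:erg} give
\[
\rho_c\le\frac{2\Phi(2\lambda)}{\log2}\le6\Phi(\lambda).
\]

Suppose now that $\ell(s)=r(s)/s$ is slowly varying at $0$. By Karamata's theorem, $\Phi(b)\sim b\ell(b)$ as $b\to0$. Fix $\gamma$, and take $w=\gamma$ and $b=\gamma^3\lambda$. By \eqref{e:second}, the pair $\varphi(x)=ar_x(b)/b$, $\psi(x)=\Phi_x(b)$ is admissible. Hence, as $\lambda\to0$,
\[
\rho_c\le\frac{a\ell(b)+\Phi(b)/\gamma}{\log(1+\gamma)}=(1+o(1))\,\frac{\gamma/(1-\gamma)+\gamma^2}{\log(1+\gamma)}\;r(\lambda).
\]
The last fraction tends to $1$ as $\gamma\to0$.
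\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{t:log}]
Take $w=\log(1/\lambda)$ and $\gamma=1/2$, so that $a\le2w\lambda$. By \eqref{e:first}, Corollary~\ref{c:logfactor} and \eqref{e:RU}, the pair $\varphi=0$, $\psi(x)=Cw\,r_x(\lambda)$ is admissible. We conclude with Proposition~\ref{p:active} and Lemma~\ref{l:erg}.
\end{proof}

\begin{rem}
For graphs in $\cU$, the system fixates almost surely when $\rho<\rho_c$. Indeed, under the degree-biased law, the event of staying active can be approximated by an event determined by a ball of fixed radius around $X_k$, equally well for all $k$. The balls around $X_0$ and $X_k$ are disjoint with probability tending to $1$. So, given $G$, the event is independent of itself. Its conditional probability is then $0$ or $1$, and is constant by ergodicity.
\end{rem}

\section{Random graphs and extremal examples}\label{s:ex}

\begin{proof}[Proof of Corollary~\ref{c:dim}]
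We have $\ell(\lambda)=r(\lambda)/\lambda=\int_0^\infty e^{-\lambda t}\,\E[e^{-tL}(o,o)]\d t$. If $d_s<2$, both bounds in Theorem~\ref{t:main} are of order $\lambda^{d_s/2}$. If $d_s>2$, then $\ell(\lambda)$ converges to the finite limit $\sum_k\E[P^k(o,o)]$. If $d_s=2$, then $\ell(\lambda)\asymp\log(1/\lambda)$, while $\ell(\lambda/K)-\ell(\lambda)$ is bounded for each fixed $K>1$. In the last two cases $\ell$ is slowly varying, and Theorem~\ref{t:main} gives $\rho_c\sim r(\lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ex}]
We root both graphs at the origin, which in the case of percolation is conditioned to lie in the infinite cluster. They then belong to $\cU$, since they come from ergodic translation-invariant subgraphs of $\Z^d$ with a unique infinite component. For the percolation cluster, Barlow \cite{Ba} proved that $\E[e^{-tL}(o,o)]\asymp t^{-d/2}$. For the uniform spanning tree, $\E[P^{2k}(o,o)]\asymp k^{-8/13}$ \cite{BCK}, which gives the same order in continuous time. Corollary~\ref{c:dim} applies with $d_s=d$ and $d_s=16/13$ respectively.
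\end{proof}

Our two extremal examples are periodic chains of complete graphs $(K_i)_{i\in\Z}$, each on $k$ vertices. In each $K_i$ we single out two vertices, the \emph{gates}, and we join the second gate of $K_i$ to the first gate of $K_{i+1}$ by a path. With a root chosen uniformly in one period, such a graph belongs to $\cU$.

\begin{proof}[The example in Theorem~\ref{t:any}]
Take $k=\lceil\lambda^{-1/3}\rceil$ and paths of length $2k$. A period has $3k-1$ vertices. Let $f$ equal $1$ on $K_0$, and decrease by $1/k$ per edge along the two adjacent paths until it vanishes. Its support $U$ is contained in one period. Since $\cE(f)=2/k$ and $\|f\|^2\ge k^2/2$, the operator $L_U$ has an eigenvalue at most $4/k^3\le4\lambda$. Thus $R_U(\lambda)\ge1/5$. By Theorem~\ref{t:main} and \eqref{e:RU},
\[
\rho_c\ge r(\lambda)\ge\frac1{15k}\ge\frac{\lambda^{1/3}}{30}.\qedhere
\]
\end{proof}

\begin{proof}[The example in Theorem~\ref{t:log}]
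Take $k=\lceil1/\lambda\rceil$ large, and paths of length $1$. All entries of $P$ are at most $1/(k-1)$, so $r(\lambda)\le p+1/(k-1)\le3\lambda$. Let
\[
j=\Big\lfloor\frac{\log k}{2\log\log k}\Big\rfloor.
\]
It suffices to show that $\rho\ge j/(2k)$ whenever the system stays active almost surely at density $\rho$.

Let $\eps\le k^{-2}$, and stabilize a finite set $V\supseteq K_0$ in the following order. Whenever the complement of $K_0$ is stable, we perform a \emph{run}. That is, we choose an active particle in $K_0$ and move it until it falls asleep, lands on an occupied site of $K_0$, or is \emph{lost}, meaning that it leaves $K_0$ or is killed. We then stabilize the complement of $K_0$ again. Let $M$ be the number of particles in $K_0$, recorded before each run and at the end. It decreases by at most one at a time.

Suppose that $M\le j$. At each jump, the particle is lost or lands on an occupied site with probability at most $3j/k$. Otherwise it then falls asleep with probability $p\ge1/(k+1)$. So a run ends in sleep with probability at least $1/(13j)$.

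A run has at most $1+1/p\le k+2$ jumps on average. Each jump lands on a gate with probability at most $2/(k-1)$, and a jump from a gate leaves $K_0$ with probability $1/k$. So a run ends in a loss with probability at most $5/k$.

It follows that the next $j$ runs complete the stabilization without loss with probability at least $(13j)^{-j}\ge k^{-1/2-o(1)}$. They contain a loss with probability at most $5j/k$. Hence, from any state with $M\le j$, the stabilization ends without loss with probability at least $1/2$. Applying this at the first time that $M=j$, if there is one, we obtain
\[
\P\big[|S_{\eps,V}\cap K_0|\ge j\big]\ge\tfrac12\,\P[\max M\ge j].
\]

The same estimates show that, on the event $\{\max M<j\}$, the number of jumps from $K_0$ is tight, uniformly in $\eps$ and $V$. Since the system stays active, this number of jumps tends to infinity as $V$ increases to $G$ and then $\eps\to0$. So $\P[\max M\ge j]\to1$. By Lemma~\ref{l:mass},
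\[
k\rho\ge\limsup_{\eps\to0}\E|S_\eps\cap K_0|\ge j/2.\qedhere
\]
\end{proof}

\begin{thebibliography}{MMVY16}

\bibitem[AL07]{AL} D.\ Aldous, R.\ Lyons. Processes on unimodular random networks. \emph{Electron. J. Probab.} \textbf{12}, 1454--1508 (2007).

\bibitem[AFG24]{AFG} A.\ Asselah, N.\ Forien, A.\ Gaudilli\`ere. The critical density for activated random walks is always less than 1. \emph{Ann. Probab.} \textbf{52} (2024).

\bibitem[ARS22]{ARS} A.\ Asselah, L.T.\ Rolla, B.\ Schapira. Diffusive bounds for the critical density of activated random walks. \emph{ALEA} \textbf{19} (2022).

\bibitem[Ba04]{Ba} M.T.\ Barlow. Random walks on supercritical percolation clusters. \emph{Ann. Probab.} \textbf{32}, 3024--3084 (2004).

\bibitem[BCK21]{BCK} M.T.\ Barlow, D.A.\ Croydon, T.\ Kumagai. Quenched and averaged tails of the heat kernel of the two-dimensional uniform spanning tree. \emph{Probab. Theory Related Fields} \textbf{181}, 57--111 (2021).

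\bibitem[BGH18]{BGH} R.\ Basu, S.\ Ganguly, C.\ Hoffman. Non-fixation for conservative stochastic dynamics on the line. \emph{Comm. Math. Phys.} \textbf{358}, 1151--1185 (2018).

\bibitem[BGHR19]{BGHR} R.\ Basu, S.\ Ganguly, C.\ Hoffman, J.\ Richey. Activated random walk on a cycle. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{55}, 1258--1277 (2019).

\bibitem[DRS10]{DRS} R.\ Dickman, L.T.\ Rolla, V.\ Sidoravicius. Activated random walkers: facts, conjectures and challenges. \emph{J. Stat. Phys.} \textbf{138}, 126--142 (2010).

\bibitem[FG24]{FG} N.\ Forien, A.\ Gaudilli\`ere. Active phase for activated random walks on the lattice in all dimensions. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{60} (2024).

\bibitem[HJJ24]{HJJ} C.\ Hoffman, T.\ Johnson, M.\ Junge. The density conjecture for activated random walk. arXiv:2406.01731 (2024).

\bibitem[HRR23]{HRR} C.\ Hoffman, J.\ Richey, L.T.\ Rolla. Active phase for activated random walk on $\Z$. \emph{Comm. Math. Phys.} \textbf{399}, 717--735 (2023).

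\bibitem[Hu22]{Hu} Y.\ Hu. Active phase for activated random walk on $\Z^2$. Preprint (2022).

\bibitem[JKM25]{JKM} M.\ Junge, H.\ Kaufman, J.\ Meisel. Mean-field limit for activated random walk on the integer lattice. arXiv:2509.10616 (2025).

\bibitem[JMM25]{JMM} M.\ Junge, J.\ Meisel, A.\ Morelli. Activated random walk on the comb. Preprint (2025).

\bibitem[KM25]{KM} H.\ Kaufman, J.\ Meisel. Asymptotic behavior of the critical density of activated random walk. arXiv:2512.00720 (2025).

\bibitem[LL24]{LL} L.\ Levine, F.\ Liang. Exact sampling and fast mixing of activated random walk. \emph{Electron. J. Probab.} \textbf{29} (2024).

\bibitem[LO18]{LO} R.\ Lyons, S.\ Oveis Gharan. Sharp bounds on random walk eigenvalues via spectral embedding. \emph{Int. Math. Res. Not.} \textbf{2018}, 7555--7605 (2018).

\bibitem[MMVY16]{MMVY} T.\ Mountford, J.-C.\ Mourrat, D.\ Valesin, Q.\ Yao. Exponential extinction time of the contact process on finite graphs. \emph{Stochastic Process. Appl.} \textbf{126}, 1974--2013 (2016).

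\bibitem[Ro20]{Ro} L.T.\ Rolla. Activated random walks on $\Z^d$. \emph{Probab. Surv.} \textbf{17}, 478--544 (2020).

\bibitem[RS12]{RS} L.T.\ Rolla, V.\ Sidoravicius. Absorbing-state phase transition for driven-dissipative stochastic dynamics on $\Z$. \emph{Invent. Math.} \textbf{188}, 127--150 (2012).

\bibitem[Sh10]{Sh} E.\ Shellef. Nonfixation for activated random walks. \emph{ALEA} \textbf{7}, 137--149 (2010).

\bibitem[ST18]{ST} A.\ Stauffer, L.\ Taggi. Critical density of activated random walks on transitive graphs. \emph{Ann. Probab.} \textbf{46}, 2190--2220 (2018).

\bibitem[Ta19]{Ta} L.\ Taggi. Active phase for activated random walks on $\Z^d$, $d\ge3$, with density less than one and arbitrary sleeping rate. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{55}, 1751--1764 (2019).

\end{thebibliography}
\end{document}
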